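\documentclass{amsart}
\usepackage{amssymb, amsmath}

\title[Small values of the canonical height]{Small values of the canonical height for a family of polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\prox}{\operatorname{prox}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\h}{\hat{h}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
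\newtheorem*{remark}{Remark}

\begin{document}
\begin{abstract}
Let $f_t$ be a one-parameter family of regular polynomial endomorphisms of $\AA^N$ over a number field, and let $P_t$ be a marked point of positive generic canonical height. We show that either an iterate of $P$ lies on a periodic curve, or
\[\h_{f_t}(P_t)\geq \epsilon\max\{1,h(t)\}\]
for all but finitely many algebraic $t$. We prove this in every dimension, for all families meeting a dense Zariski open set of maps, and for all triangular families. For these families it establishes the case of marked points in the relative dynamical Manin--Mumford and Bogomolov conjectures of DeMarco and Mavraki.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ and a smooth projective curve $X/k$, with function field $K$, and let $h$ be a height on $X$ of degree one. A polynomial map $f:\AA^N\to\AA^N$ of degree $d\geq 2$ over $K$ is \emph{regular} if it extends to an endomorphism of $\PP^N$. It then induces an endomorphism $f_\infty$ of the hyperplane at infinity. For $P\in\AA^N(K)$, Call and Silverman \cite{call-silv} proved that the canonical heights of the specializations satisfy
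\begin{equation}\label{eq:cs}\h_{f_t}(P_t)=\h_f(P)h(t)+o(h(t)).\end{equation}
For $N=1$, Ingram \cite{ingram} showed that the left side is a Weil height on $X$ up to a bounded error, as Tate \cite{tate} had done for elliptic surfaces. He later treated a class of maps in several variables \cite{ingram2}.

These estimates describe the large values of $\h_{f_t}(P_t)$. When $\h_f(P)>0$, they confine the parameters for which $P_t$ is preperiodic to a set of bounded height, but they cannot decide whether there are finitely many. For $N=1$ there are always infinitely many. For $N\geq 2$, a preperiodic specialization is an unlikely intersection, of the kind studied by Masser and Zannier \cite{mz} for elliptic curves. DeMarco and Mavraki \cite[Conjecture~1.3 and Remark~1.4]{dm} conjecture that $\h_{f_t}(P_t)$ can tend to zero along an infinite sequence only if $P$ lies on a dynamically special curve.

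Most of what is known concerns maps which act on each coordinate separately. This work begins with Baker and DeMarco \cite{baker-demarco} and Ghioca, Hsia and Tucker \cite{ght}. Favre and Gauthier \cite{fg} treat general pairs of non-integrable polynomials, using a refinement of Ingram's theorem, and we refer to \cite{dm2} for recent work on rational functions. For maps which do not split, Dujardin, Favre and Ruggiero \cite{dfr} treat constant maps of $\AA^2$, away from superattracting orbits at infinity. Further partial results in dimension two are in \cite{nz, zhong}. Here we allow both an arbitrary dimension and a varying map.

Say that $f$ has \emph{small multiplicities at infinity} if, for every $s\geq 1$, the local degree of $f_\infty^s$ at each of its fixed points in $\PP^{N-1}(\overline K)$ is less than $d^s$. By a \emph{periodic curve} we mean an irreducible curve in $\AA^N_{\overline K}$ which is mapped to itself by an iterate of $f$.

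\begin{theorem}\label{th:main}
Let $N\geq 2$, let $f$ be a regular polynomial endomorphism of $\AA^N$ over $K$ with small multiplicities at infinity, and let $P\in\AA^N(K)$ satisfy $\h_f(P)>0$. If no iterate of $P$ lies on a periodic curve, then there is an $\epsilon>0$ such that
\[\h_{f_t}(P_t)\geq\epsilon\max\{1,h(t)\}\]
for all but finitely many $t\in X(\overline k)$.
\end{theorem}

The hypothesis on $f$ holds if $f_\infty$ has no periodic critical point over $\overline K$. It also holds if, for some $s$, all local degrees of $f_\infty^s$ are less than $d^s$. For fixed $s$ the latter is a Zariski open condition, and by Dinh and Sibony \cite[Lemma~5.4.5]{ds} it is non-empty for a suitable $s=s(N,d)$. Thus there is a dense Zariski open set of regular polynomial endomorphisms such that Theorem~\ref{th:main} applies to every family having at least one member in that set. Nothing is assumed about how the family degenerates.

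Call an infinite sequence of distinct $t_j\in X(\overline k)$ \emph{small} if $\h_{f_{t_j}}(P_{t_j})\to 0$.

\begin{corollary}\label{cor:main}
Let $f$ be as in Theorem~\ref{th:main}, and let $\h_f(P)>0$. The following are equivalent.
\begin{enumerate}
\item The point $P_t$ is preperiodic for $f_t$ for infinitely many $t\in X(\overline k)$.
\item There is a small sequence of parameters.
\item An iterate of $P$ lies on a periodic curve.
\end{enumerate}
\end{corollary}

Split maps have large multiplicities at infinity. So do the more general \emph{triangular} maps, whose $i$th coordinate depends only on the first $i$ variables. The method applies to these as well.

\begin{theorem}\label{th:triangular}
The conclusions of Theorem~\ref{th:main} and Corollary~\ref{cor:main} hold for every regular triangular polynomial endomorphism of $\AA^N$ over $K$.
\end{theorem}

Both theorems come from a result with no hypothesis on multiplicities. Let $Y\subseteq\AA^N$ be a geometrically irreducible closed subvariety over $K$, let $\overline Y$ be its closure in $\PP^N$, and let $Y_\infty=\overline Y\setminus Y$. Say that $f:Y\to Y$ is \emph{regular of degree $d\geq 2$} if it is given by polynomials of degree at most $d$ whose homogeneous parts of degree $d$ have no common zero on $Y_\infty$. Then $f$ extends to a finite endomorphism of $\overline Y$ of degree $d^{\dim Y}$. For $P\in Y(K)$ and $z\in X(\overline k)$, put
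\[\lambda_z=\lim_{n\to\infty}d^{-n}\max\{0,-\ord_z f^n(P)\},\]
where the order of a tuple is the least order of its entries. Thus $\h_f(P)=\sum\lambda_z$, and for $N=1$ the divisor $\sum\lambda_z(z)$ is the one in Ingram's theorem. Given $\beta\in X(\overline k)$, extend $\ord_\beta$ to $\overline K$, and measure proximity in $\PP^N(\overline K)$ by
\[\prox(a,b)=\min_{i,j}\ord_\beta(a_ib_j-a_jb_i)-\ord_\beta(a)-\ord_\beta(b)\geq 0.\]

\begin{theorem}\label{th:attraction}
Let $f:Y\to Y$ be regular of degree $d$, let $P\in Y(K)$ have Zariski dense orbit in $Y$, and suppose that there is a small sequence of parameters. For every $\beta$ with $\lambda_\beta>0$, there are a periodic point $p\in Y_\infty(\overline K)$ and a $c>0$ such that
\begin{equation}\label{eq:attraction}\prox\left(f^n(P),f^n(p)\right)\geq cd^n\end{equation}
for all large $n$. Let $s$ be the period of $p$.
\begin{enumerate}
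\item If $f$ is the restriction of a regular endomorphism of $\AA^N$, then the local degree of $f_\infty^s$ at $p$ is at least $d^{s(\dim Y-1)}$.
\item If $\overline Y$ is normal, then $p$ is the only preimage of $p$ in $\overline Y$ under $f^s$.
\end{enumerate}
\end{theorem}

As in \cite{dfr}, the proof starts from Zhang's inequality, which forces the escape rate to be harmonic wherever it is positive. For a constant map, the same inequality shows that the point $P_\beta$ at infinity is preperiodic, and one can work near its orbit. In a family, the map $f_\beta$ need not exist, and we have to construct the point $p$ over $\overline K$.

To do so, we show that at all but boundedly many scales, the point $f^n_t(P_t)\in\PP^N(\CC)$ is nearly constant on a definite part of the escape locus. Siegel's lemma converts this into very good $\beta$-adic approximations of $f^n(P)$ by points at infinity of bounded degree over $K$. The model for this step is the rationality of integral power series of bounded characteristic \cite{cantor}. We then show that the approximations follow a single orbit, which is finite. The final step is Runge's method, in the spirit of Xie \cite{xie}. Multiplicities at infinity also play a role in the work of Yang and Zheng \cite{yz} on the dynamical Mordell--Lang conjecture.

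\begin{remark}
We do not prove Theorem~\ref{th:main} for all regular polynomial endomorphisms. Theorem~\ref{th:attraction} shows that, in any counterexample, the orbit of $P$ is attracted to a cycle of high multiplicity at each point of $\sum\lambda_z(z)$. For triangular maps we exclude this by varying the compactification. The case $\h_f(P)=0$, which we leave aside, is described by Gauthier and Vigny \cite{gv}.
\end{remark}


\section{Local and global heights}

Until the end of Section~\ref{sec:attraction}, we keep the hypotheses of Theorem~\ref{th:attraction} and fix $\beta$ with $\lambda_\beta>0$. We enlarge $k$ whenever convenient. The letters $C$ and $c$ denote positive constants, which may change from line to line and depend only on the data fixed once and for all. We write $M_k$ for the set of places, $n_v=[k_v:\QQ_v]/[k:\QQ]$, and $\|\cdot\|_v$ for the maximum norm. The operator $dd^c$ is normalized by $dd^c\log|z|=\delta_0$.

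Put $x_n=f^n(P)$ and $\xi_n=[1:x_n]$. Choose a finite set $\Sigma\subseteq X(k)$ containing $\beta$, let $U=X\setminus\Sigma$, and let $u$ be a tuple of generators of the $k$-algebra $k[U]$. Let $m_z$ be the order of the pole of $u$ at $z$, so that $m_z\geq 1$ on $\Sigma$ and $m_z=0$ on $U$. Put
\[\ell_v=\log^+\|u\|_v+c_v,\]
where the $c_v\geq 0$ vanish for almost all $v$, and $c_v\geq 1$ for archimedean $v$. If $\Sigma$ and the $c_v$ are large enough, then $x_n\in k[U]^N$, and the Nullstellensatz gives
\[\left|\log^+\|x_{n+1}\|_v-d\log^+\|x_n\|_v\right|\leq C\ell_v\]
on the Berkovich analytification of $U$ at $v$. Hence the local canonical height $G_v=\lim d^{-n}\log^+\|x_n\|_v$ is continuous there, and
\begin{equation}\label{eq:green}
\left|d^nG_v-\log^+\|x_n\|_v\right|\leq C\ell_v,\qquad
\left|d^n\lambda_z-\max\{0,-\ord_z x_n\}\right|\leq Cm_z.
\end{equation}

We recall three facts about arithmetic intersection numbers on $X$; see \cite{zhang, clt}. Let $w$ be a non-constant tuple in $k[U]$, and let $\rf$ be a multiplicative $M_k$-divisor in the sense of \cite{lang}. The functions $g_v=\log^+(\|w\|_v/\rf(v))$ define a semipositive adelic metric on the polar divisor $\sum m_z(g)(z)$ of $w$. Write $h_g$ for the resulting height on $X(\overline k)$, and $\mu_{g,v}$ for the curvature measures. These are positive, have mass $\deg g=\sum m_z(g)$, and do not charge $\Sigma$. The notation extends by linearity to positive rational combinations of such $g$. First, for $R\in K^*$,
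\begin{equation}\label{eq:mahler}
\sum_v n_v\int\log|R|_v\,d\mu_{g,v}=\sum_{z\in X(\overline k)}\ord_z(R)h_g(z).
\end{equation}
Second, the intersection number
\begin{equation}\label{eq:pairing}
\langle g,g'\rangle=\sum_{z\in\Sigma}m_z(g')h_g(z)+\sum_v n_v\int g'_v\,d\mu_{g,v}
\end{equation}
is symmetric and bilinear. Third, Zhang's inequality \cite[Theorem~1.10]{zhang} gives
\begin{equation}\label{eq:zhang}
\langle g,g\rangle\leq 2\deg(g)\liminf_{j\to\infty}h_g(t_j)
\end{equation}
for any sequence of distinct points $t_j$. When all the $M_k$-divisors involved are trivial, every term in \eqref{eq:pairing} is non-negative.

Let $G^{(l)}_v=d^{-l}\log^+\|x_l\|_v$, with height $h_l$ and curvature measures $\mu_{l,v}$.

\begin{lemma}\label{lem:small}
As $l\to\infty$, we have
\[\sum_v n_v\int G_v\,d\mu_{l,v}\to 0,\qquad h_l(z)\to 0\quad\text{if }\lambda_z>0.\]
Moreover, $\sum n_v\int\ell_v\,d\mu_{l,v}$ and the numbers $h_l(z)$, for $z\in\Sigma$, remain bounded.
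\end{lemma}

\begin{proof}
A small sequence $t_j$ has bounded height by \eqref{eq:cs}. So \eqref{eq:green} gives $\limsup_j h_l(t_j)\leq Cd^{-l}$, and \eqref{eq:zhang} gives $\langle G^{(l)},G^{(l)}\rangle\leq Cd^{-l}$. Applying \eqref{eq:zhang} to $G^{(l)}+\log^+\|u\|$ shows that $\langle G^{(l)},\log^+\|u\|\rangle\leq C$. Expand both pairings by \eqref{eq:pairing}, and use that the terms are non-negative. Finally, $G_v\leq G_v^{(l)}+Cd^{-l}\ell_v$.
\end{proof}

Fix an embedding $\overline k\subseteq\CC$. We omit the subscript $v$ at the corresponding place. The function $G$ is subharmonic on $U(\CC)$, and $\mu_l\to\mu=dd^cG$ vaguely there. By Lemma~\ref{lem:small},
\begin{equation}\label{eq:harmonic}\int G\,d\mu=0,\end{equation}
so $G$ is harmonic on $\{G>0\}$. If $\zeta$ is a local coordinate at $z\in\Sigma$, then \eqref{eq:green} gives $G=(\lambda_z+o(1))\log|1/\zeta|$. Let $\Omega$ be the component of $\{t\in U(\CC):G(t)>0\}$ which contains a punctured neighbourhood of $\beta$.

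For $a\geq 0$ and $T\geq 1$, say that a non-zero $R\in k[U]$ has \emph{size $(a,T)$} if
\[\Psi_v=aG_v+T\ell_v-\log|R|_v\geq 0\]
at every place $v$. In this case we put
\[e_z=\ord_z(R)+a\lambda_z+Tm_z.\]
The behaviour of $\Psi$ near $z$ shows that $e_z\geq 0$. The point of the next lemma is that its constants do not depend on $a$.

\begin{lemma}\label{lem:liouville}
There is a smooth positive measure $\sigma$ on a small loop in $\Omega$ around $\beta$ such that, for every $R$ of size $(a,T)$,
\begin{gather}
\int\Psi\,d\mu+\sum_{z\in U(\CC)}e_zG(z)\leq CT,\label{eq:zeros}\\
\int\Psi\,d\sigma\leq C(T+e_\beta).\label{eq:loop}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:mahler} and Lemma~\ref{lem:small},
\begin{align*}
\sum_v n_v\int\Psi_v\,d\mu_{l,v}+\sum_z e_zh_l(z)
&=\sum_v n_v\int(aG_v+T\ell_v)\,d\mu_{l,v}+\sum_{z\in\Sigma}(a\lambda_z+Tm_z)h_l(z)\\
&\leq CT+o(1)
\end{align*}
as $l\to\infty$ with $R$, $a$ and $T$ fixed. All terms on the left are non-negative. Keep the integral at our archimedean place, and the contribution of that place to the heights of the zeros of $R$ in $U$. Since $\Psi$ is lower semicontinuous, we obtain \eqref{eq:zeros} in the limit.

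Next choose a non-constant $w\in k[U]$ whose only pole is $\beta$. We claim that there is an $M_k$-divisor $\rf$ with
\[g_v:=\log^+(|w|_v/\rf(v))\leq CG_v\]
for all $v$. Let $C'$ be an integer for which \eqref{eq:green} holds, and fix $n$ and $i$ such that $x_{n,i}$ has a pole at $\beta$ of order greater than $C'm_\beta+\deg w$. The functions $w/x_{n,i}$ and $wu_j^{C'}/x_{n,i}$ are regular at $\beta$. They are therefore bounded by an $M_k$-divisor on the sets $\{|w|_v>\rf(v)\}$, for a suitable $\rf$; see \cite[Chapter~10]{lang}. On these sets \eqref{eq:green} gives $d^nG_v\geq\log|w|_v-c'_v$, with $c'_v=0$ for almost all $v$. Enlarging $\rf$ proves the claim. We take $\rf$ so large at our archimedean place that $\sigma=\mu_g$ is carried by a small loop in $\Omega$.

By the claim and Lemma~\ref{lem:small}, $\langle G^{(l)},g\rangle\to 0$. Computing this pairing in the other order, and using \eqref{eq:green}, we find
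\[\sum_z\lambda_zh_g(z)+\sum_v n_v\int G_v\,d\mu_{g,v}=0.\]
Together with \eqref{eq:mahler}, this yields
\[\sum_v n_v\int\Psi_v\,d\mu_{g,v}+\sum_z e_zh_g(z)\leq CT.\]
As $h_g(z)\geq 0$ for $z\neq\beta$, we obtain \eqref{eq:loop}.
\end{proof}


\section{Analytic properties}

Let $G_0$ be equal to $G$ on $\Omega$, and to zero on the rest of $U(\CC)$. Both $G_0$ and $G-G_0$ are continuous and subharmonic, so $\mu_0=dd^cG_0$ satisfies $0\leq\mu_0\leq\mu$. Let $B$ be the set of $z\in\Sigma$ with $\lambda_z>0$ having a punctured neighbourhood in $\Omega$. Near such a point, $G_0$ is positive and harmonic, so it differs from $\lambda_z\log|1/\zeta|$ by a harmonic function. Near the other points of $\Sigma$ we have $0\leq G_0=o(\log|1/\zeta|)$, so $G_0$ extends across them as a bounded subharmonic function.

For $r>0$, define $\omega_r=dd^c\max\{G_0,r\}$ on $X(\CC)\setminus B$. The measures $\mu_0$ and $\omega_r$ have no atoms, and both have mass $\sum_{z\in B}\lambda_z>0$. The measure $\omega_r$ is carried by $\{t\in\Omega:G(t)=r\}$.

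\begin{lemma}\label{lem:level}
For every $R$ of size $(a,T)$ and every $0<r\leq 1$,
\[\int\Psi\,d\omega_r\leq C(T+re_\beta).\]
\end{lemma}

\begin{proof}
For any $r>0$, let $\Gamma_r=\min\{G_0,r\}$, with value $r$ on $B$. This is locally a difference of bounded subharmonic functions on $X(\CC)$, and $dd^c\Gamma_r=\mu_0-\omega_r$. Write $dd^c\ell=\nu-\sum m_z\delta_z$, where $\nu$ is a finite positive measure. Apply Green's formula to $\log|R|$ and to $\ell$, and use $\int G\,d\omega_r=\sum\lambda_z\Gamma_r(z)$. This gives
\begin{equation}\label{eq:jensen}
\int\Psi\,d\omega_r=\int\Psi\,d\mu_0+\sum_z e_z\Gamma_r(z)-T\int\Gamma_r\,d\nu.
\end{equation}

Fix $r_0$ so large that $\omega_{r_0}$ is a smooth measure on small loops around the points of $B$. Choose a domain $\Omega'\Subset\Omega$ containing the supports of $\omega_{r_0}$ and $\sigma$. The Green potentials of these two measures in $\Omega'$ are comparable, by the maximum principle. The Riesz decomposition and Harnack's inequality therefore give $\int\Psi'\,d\omega_{r_0}\leq C\int\Psi'\,d\sigma$ for every non-negative superharmonic $\Psi'$ on $\Omega'$. Take $\Psi'=aG+T\sup_{\Omega'}\ell-\log|R|$, which lies between $\Psi$ and $\Psi+CT$. By \eqref{eq:loop},
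\[\int\Psi\,d\omega_{r_0}\leq C(T+e_\beta).\]
Now \eqref{eq:jensen} with $r=r_0$ shows that $e_z\leq C(T+e_\beta)$ for every $z\in\Sigma$ with $\Gamma_{r_0}(z)>0$. At the other points of $\Sigma$, all the $\Gamma_r$ vanish.

Finally apply \eqref{eq:jensen} with $r\leq 1$. The points of $\Sigma$ contribute at most $Cr(T+e_\beta)$. The integral against $\mu_0$ and the points of $U$ contribute at most $CT$, by \eqref{eq:zeros}.
\end{proof}

We next find discs on which $x_m$ is bounded and $d^mG_0$ varies by a definite amount. Fix coordinate discs $V'\Subset V\Subset U(\CC)$ with $\mu_0(V')>0$. Write $\DD$ for the unit disc.

\begin{lemma}\label{lem:discs}
There is a $c_0>0$ such that, for every $m\geq 0$, there are univalent maps $\phi_i:\DD\to V\cap\{G<d^{-m}\}$, numbering between $cd^m$ and $Cd^m$, with the following properties.
\begin{enumerate}
\item No point lies in more than $C$ of the sets $\phi_i(\frac34\DD)$.
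\item The functions $u\circ\phi_i$ and $x_m\circ\phi_i$ are bounded by $C$.
\item The functions $g_i=d^mG_0\circ\phi_i$ satisfy $0\leq g_i\leq 1$, $g_i(0)=0$, and $\max_{|z|\leq 1/2}g_i\geq c_0$.
\item The family of all the $g_i$, as $m$ and $i$ vary, is locally equicontinuous.
\end{enumerate}
\end{lemma}

\begin{proof}
By the maximum principle, each component of $V_m=V\cap\{G<d^{-m}\}$ is simply connected. For $t\in V'\cap\Supp\mu_0$ we have $G(t)=0$. Let $\phi_t$ be a Riemann map from $\DD$ onto the component of $V_m$ containing $t$, with $\phi_t(0)=t$.

By \eqref{eq:green}, for each fixed $j\geq 0$ the functions $x_{m+j}\circ\phi_t$ are bounded independently of $m$ and $t$. This gives (2). Since $d^mG=d^{-j}\log^+\|x_{m+j}\|+O(d^{-j})$ on $V$, it also shows that the functions $d^mG\circ\phi_t$ are locally equicontinuous. The same holds with $G_0$ in place of $G$, because $G$ vanishes on $V\cap\partial\Omega$. This gives (4).

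Fix a smooth function $0\leq\chi\leq 1$, compactly supported in $V$ and equal to $1$ near $\overline{V'}$. Testing the inequality $dd^cG\geq 0$ against $\chi^2\min\{G,d^{-m}\}$ gives
\[\int_{V_m}\chi^2|\nabla G|^2\leq d^{-m}\int|\nabla\chi^2|\,|\nabla G|\leq Cd^{-m}.\]
So $\theta=\chi\max\{0,1-d^mG\}$ lies in $W_0^{1,2}(V_m)$, and $\int|\nabla\theta|^2\leq Cd^m$. We use the Poincar\'e inequality of the hyperbolic plane,
\[\int_\DD\frac{\psi^2}{(1-|z|^2)^2}\leq\int_\DD|\nabla\psi|^2\qquad(\psi\in W_0^{1,2}(\DD)).\]
Applied to each component of $V_m$, it shows that the integral of $\theta^2$ against hyperbolic area is at most $Cd^m$.

Consider points $t_i\in V'\cap\Supp\mu_0$ such that $t_j\notin\phi_{t_i}(\frac14\DD)$ for $i\neq j$, and put $\phi_i=\phi_{t_i}$. These points are uniformly separated in the hyperbolic metric, so (1) holds. By equicontinuity, $\theta\circ\phi_i\geq\frac12$ on a fixed disc about $0$. Hence there are at most $Cd^m$ such points.

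Take a maximal such set, so that the $\phi_i(\frac14\DD)$ cover $V'\cap\Supp\mu_0$. By Jensen's formula,
\[d^m\mu_0(V')\leq\sum_i(dd^cg_i)\left(\tfrac14\DD\right)\leq C\sum_i\max_{|z|\leq 1/2}g_i.\]
There are at most $Cd^m$ maxima on the right, each at most $1$. So at least $cd^m$ of them exceed a suitable $c_0>0$, and we discard the other indices.
\end{proof}

Let $\FS$ be the Fubini--Study form on $\PP^N(\CC)$, and let $\dist$ be the chordal distance. In the next two lemmas, it is essential that $c_1$ and $c_2$ do not depend on $\delta$ or $\rho$.

\begin{lemma}\label{lem:atom}
There is a $c_1>0$ such that, for all $\delta>0$ and $0<\rho<c_0/2$, there is an $\epsilon>0$ with the following property. Let $g$ be one of the functions $g_i$, and let $\xi:\DD\to\PP^N(\CC)$ be holomorphic, with
\[\int_{\frac34\DD\cap\{g>\rho\}}\xi^*\FS\leq\epsilon.\]
Then for some $b\in\PP^N(\CC)$, the set $\{z\in\frac34\DD:\dist(\xi(z),b)<\delta\}$ has measure at least $c_1$ for $dd^c\max\{g,\rho\}$.
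\end{lemma}

\begin{proof}
By Lemma~\ref{lem:discs}, $g\geq 3c_0/4$ on some disc $D_0\subseteq\frac34\DD$ of fixed radius. If $\epsilon$ is small in terms of $\delta$, then Poincar\'e's inequality on $D_0$ provides a $b$ such that $\dist(\xi,b)<\delta/2$ on at least half of $D_0$.

Take a smooth function from $\PP^N(\CC)$ to $[0,1]$ which equals $1$ within distance $\delta/2$ of $b$, and is supported within distance less than $\delta$. Let $\psi$ be its composition with $\xi$. Since $\xi$ is holomorphic, $|\nabla\psi|^2+|\Delta\psi|$ is bounded by a constant $C_\delta$ times the density of $\xi^*\FS$. Put $g^+=\max\{g-\rho,0\}$ and $w=g^+\psi$. Then $0\leq w\leq g$ and $\int_{D_0}w\geq c$. As distributions,
\[\Delta w=\psi\,\Delta g^++2\operatorname{div}(g^+\nabla\psi)-g^+\Delta\psi.\]
On $\frac34\DD$, the $L^1$-norms of $g^+\nabla\psi$ and $g^+\Delta\psi$ tend to zero with $\epsilon$, for fixed $\delta$.

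Suppose that no $c_1$ works. For $c_1=1/j$, choose $\delta_j$ and $\rho_j$ for which the assertion fails, and then a counterexample with $\epsilon$ so small that these two norms are at most $1/j$. The resulting functions $w_j$ satisfy $\Delta w_j\to 0$ on $\frac34\DD$. Along a subsequence, the $w_j$ converge weakly to a harmonic function $w_\infty$, and the corresponding functions $g$ converge uniformly to a continuous $g_\infty$. We have $0\leq w_\infty\leq g_\infty$ and $g_\infty(0)=0$, while $\int w_\infty\geq c$. This contradicts the minimum principle.
\end{proof}

\begin{lemma}\label{lem:scales}
There is a $c_2>0$ such that, for all $\delta>0$ and $0<\rho<c_0/2$, there is an $M$ with the following property. For every $n$, and all but at most $M$ integers $m\geq 0$, one can attach points $b_i\in\PP^N(\CC)$ to the maps $\phi_i$ of Lemma~\ref{lem:discs} so that the set
\[S=\bigcup_i\left\{t\in\phi_i\left(\tfrac34\DD\right):\dist(\xi_n(t),b_i)<\delta\right\}\]
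satisfies $\omega_{\rho d^{-m}}(S)\geq c_2$.
\end{lemma}

\begin{proof}
By \eqref{eq:green}, we have $\xi_n^*\FS=dd^c(d^nG+\varrho_n)$, where the $\varrho_n$ are uniformly bounded on compact subsets of $U(\CC)$. Let $\chi\geq 0$ be smooth, compactly supported in $U(\CC)$, and equal to $1$ on $V$. By \eqref{eq:harmonic},
\[\int_V G\,\xi_n^*\FS\leq\int\chi G\,dd^c\varrho_n=\int\varrho_n\,dd^c(\chi G)\leq C,\]
since $dd^c(\chi G)$ is a finite signed measure. Put
\[E_m=\sum_i\int_{\frac34\DD\cap\{g_i>\rho\}}(\xi_n\circ\phi_i)^*\FS\leq C\int_{V\cap\{G>\rho d^{-m}\}}\xi_n^*\FS.\]
The sum of $d^{-m}$ over those $m$ with $\rho d^{-m}<G$ is at most $2G/\rho$, and so $\sum_m d^{-m}E_m\leq C/\rho$.

Let $\epsilon$ be given by Lemma~\ref{lem:atom}. There are at least $cd^m$ summands in $E_m$. Hence, apart from a number of $m$ bounded in terms of $\rho$ and $\epsilon$, at least half of the summands are at most $\epsilon$. Apply Lemma~\ref{lem:atom} to these, and choose the remaining $b_i$ arbitrarily. Since $dd^c\max\{g_i,\rho\}=d^m\phi_i^*\omega_{\rho d^{-m}}$, and the discs have bounded overlap, the lemma follows.
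\end{proof}


\section{Proof of Theorem~\ref{th:attraction}}\label{sec:attraction}

In this section $h$ denotes the absolute height on $\PP^N(\overline K)$, normalized to be the degree on $\PP^N(K)$, and $\ord=\ord_\beta$. The height of a polynomial is the projective height of its coefficients. Liouville's inequality states that $\ord(y)\leq[K(y):K]\,h(y)$ for $y\in\overline K^*$. Fix $n_0$ such that $-\ord(x_n)\geq\frac12\lambda_\beta d^n$ for $n\geq n_0$.

\begin{lemma}\label{lem:approx}
There is a constant $C_*$ such that, for every $\Lambda>0$, there is an $M$ with the following property. For every $n\geq n_0$, and all but at most $M$ integers $m\geq 0$, there is a point $b\in\PP^N(\overline K)$ on the hyperplane at infinity with
\[[K(b):K]\leq C_*,\qquad h(b)\leq C_*d^m,\qquad\prox(\xi_n,b)\geq\min\left\{\Lambda d^m,\tfrac12\lambda_\beta d^n\right\}.\]
\end{lemma}

\begin{proof}
We will choose positive constants $\kappa$, $A$, $\eta$ and $\delta$, in this order, independently of $\Lambda$, $m$ and $n$. Afterwards we choose $\rho$, depending also on $\Lambda$. Let $m$ be an integer to which Lemma~\ref{lem:scales} applies, with points $b_i$ and set $S$.

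Renumber the coordinates so that $\ord(x_{n,1})=\ord(x_n)$. It suffices to approximate each ratio $y=x_{n,j}/x_{n,1}$ to order $\Lambda d^m$ by an element of $\overline K$ of degree at most $C$ and height at most $Cd^m$. Fix $j$, and note that $\ord(y)\geq 0$.

We first construct an auxiliary polynomial. The map $[1:u:x_m]$ sends $X$ birationally onto a curve of degree between $cd^m$ and $Cd^m$. For $D$ large in terms of all the other data, we can therefore choose between $cDd^m$ and $CDd^m$ linearly independent functions $\mathfrak n_\alpha$ among the monomials of degree at most $D$ in $(u,x_m)$. Consider forms
\[Q(Z_0,Z_1)=\sum_\alpha\sum_{l=0}^D q_{\alpha,l}\,\mathfrak n_\alpha Z_0^{D-l}Z_1^l,\qquad q_{\alpha,l}\in\ZZ,\quad|q_{\alpha,l}|\leq e^D.\]
The number of coefficients is at least $cD^2d^m$, and we may assume that it is at most $e^D$.

For each $i$, choose unitary coordinates $(L_i,L_i')$ on $\CC^2$ such that $L_i$ vanishes on the pair formed by the coordinates of $b_i$ with indices $1$ and $j$. Expand $Q$ along $\phi_i$ as
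\[\sum_{e\geq 0}\sum_{l=0}^D Q_{i,e,l}\,z^eL_i^l(L_i')^{D-l}.\]
By Lemma~\ref{lem:discs}(2) and Cauchy's estimates, $|Q_{i,e,l}|\leq\exp(C_0D)$ for a constant $C_0$. Choose $A$ with $(3/4)^A\leq\exp(-C_0-\kappa)$. We ask that
\begin{equation}\label{eq:siegel}|Q_{i,e,l}|\leq\exp(-\kappa D)\qquad\text{for all $i$, all $e\leq AD$, and all $l\leq\eta D$.}\end{equation}
This concerns at most $CA\eta D^2d^m$ linear forms in the $q_{\alpha,l}$. Their joint range is covered by $\exp(C(C_0+\kappa+1)A\eta D^3d^m)$ boxes having diameter at most $\exp(-\kappa D)$ in each coordinate. There are at least $\exp(cD^3d^m)$ choices of $0\leq q_{\alpha,l}\leq e^D$. If $\eta$ is small in terms of $\kappa$ and $A$, then two choices fall in the same box, and their difference is a non-zero $Q$ satisfying \eqref{eq:siegel}.

Choose $\delta<1/4$ with $(2\delta)^\eta\leq\exp(-C_0-\kappa)$, and put $\tau=1/\log(1/\delta)<1$. Summing the expansion gives
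\[|Q|\leq 24\cdot 2^D\exp(-\kappa D)\qquad\text{for }|z|\leq\tfrac34,\ |L_i|\leq 2\delta,\ |L_i'|\leq 2.\]
Let $Q_\nu=\frac1{\nu!}\partial^\nu Q/\partial Z_1^\nu$, and let $R=Q_\nu(x_{n,1},x_{n,j})$ with $0\leq\nu\leq\tau D$. On the $i$th piece of $S$, the vector $(x_{n,1},x_{n,j})$ divided by the Euclidean norm of $(1,x_n)$ satisfies $|L_i|\leq\delta$ and $|L_i'|\leq 1$. Cauchy's estimate on a circle of radius $\delta$ loses a factor $\delta^{-\nu}\leq e^D$. By homogeneity and \eqref{eq:green}, we obtain
\begin{equation}\label{eq:smallR}\log|R|\leq(D-\nu)d^nG+(C-\kappa)D\qquad\text{on }S.\end{equation}

We now deduce that $R$ has high order at $\beta$. If $R\neq 0$, then by \eqref{eq:green} it has size $(a,T)$, with $a=(D-\nu)d^n+Dd^m$ and $T=CD$. By \eqref{eq:smallR}, $\Psi\geq(\kappa-C)D$ on $S$, and $\Psi\geq 0$ everywhere. Lemmas~\ref{lem:level} and~\ref{lem:scales} give
\[c_2(\kappa-C)D\leq C(D+\rho d^{-m}e_\beta).\]
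The constants here do not depend on $\kappa$, $A$, $\eta$, $\delta$ or $\rho$. We fix $\kappa$ so large that this inequality forces $e_\beta\geq Dd^m/\rho$. On the other hand, $R=x_{n,1}^{D-\nu}Q_\nu(1,y)$, so \eqref{eq:green} gives $e_\beta\leq\ord Q_\nu(1,y)+CDd^m$. Put $\Theta=d^m/(2\rho)$. For small $\rho$ we conclude that
\begin{equation}\label{eq:order}\ord Q_\nu(1,y)\geq D\Theta\qquad(0\leq\nu\leq\tau D).\end{equation}
This also holds when $R=0$.

It remains to select a root of $F(Z)=Q(1,Z)\in K[Z]$. The poles of its coefficients are bounded by a common divisor of degree at most $C_1Dd^m$, for a constant $C_1$. Hence $h(F)\leq C_1Dd^m$ and $|\ord F|\leq C_1Dd^m$, where $\ord F$ is the least order of a coefficient. By Gauss's lemma,
\[\min_\nu\{\ord Q_\nu(1,y)+\nu\Theta\}=\ord F+\sum_{F(\gamma)=0}\min\{\Theta,\max\{0,\ord(y-\gamma)\}\},\]
with roots counted with multiplicity. By \eqref{eq:order}, the left side is at least $\tau D\Theta-C_1Dd^m$. For small $\rho$, the sum over the roots is therefore at least $\frac34\tau D\Theta$. Call a root \emph{close} if $\ord(y-\gamma)\geq\tau\Theta/4$. The other roots contribute at most $\frac14\tau D\Theta$, so there are at least $\tau D/2$ close roots.

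Degree and height are additive over the irreducible factors of $F$ in $K[Z]$. Thus some irreducible factor $F_0$ has a number $n'$ of close roots satisfying
\begin{equation}\label{eq:factor}n'\geq\frac\tau4\left(\deg F_0+\frac{h(F_0)}{C_1d^m}\right).\end{equation}
The product formula for the discriminant of $F_0$ gives
\[n'(n'-1)\frac{\tau\Theta}4\leq 2\deg(F_0)h(F_0)\leq 2\left(\frac{4n'}\tau\right)^2C_1d^m.\]
If $\rho$ is small enough, this forces $n'=1$. Then \eqref{eq:factor} shows that the close root of $F_0$ has degree at most $4/\tau$ and height at most $4C_1d^m/\tau$. It approximates $y$ to order $\tau d^m/(8\rho)$, which exceeds $\Lambda d^m$ for small $\rho$.
\end{proof}

So far the approximations at different times $n$ are unrelated. The bound on the number of exceptional scales will allow us to follow one of them forever.

\begin{lemma}\label{lem:periodic}
There is a periodic point $p\in Y_\infty(\overline K)$ satisfying \eqref{eq:attraction}.
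\end{lemma}

\begin{proof}
Consider the points $b\in Y_\infty(\overline K)$ with $[K(b):K]\leq C_*$. This set is mapped into itself by $f$. For such a $b$ and $n\geq n_0$, define the possibly empty interval
\[I_n(b)=[\alpha(b),\gamma_n(b)],\qquad\alpha(b)=\log_d\max\{1,\h_f(b)\},\quad\gamma_n(b)=\log_d\prox(\xi_n,b).\]
There is a constant $C_2$ for which the following hold.
\begin{enumerate}
\item[(a)] We have $I_n(b)\subseteq[0,n+C_2]$. If $b\neq b'$, then $I_n(b)\cap I_n(b')$ has length at most $C_2$.
\item[(b)] We have $\alpha(f(b))\leq\alpha(b)+1$, with equality if $\alpha(b)>0$. If $I_n(b)$ has length at least $C_2$, then $\gamma_{n+1}(f(b))\geq\gamma_n(b)-1$.
\item[(c)] For every $L$ there is an $M(L)$ such that, for every $n\geq n_0$ and all but $M(L)$ integers $m\in[0,n]$, the interval $[m,m+L]$ is contained in some $I_n(b)$.
\end{enumerate}
Indeed, $\prox(\xi_n,b)\leq-\ord(x_n)$, and $\h_f=h+O(1)$ on $\overline Y(\overline K)$. For $b\neq b'$, the ultrametric and Liouville inequalities give
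\begin{equation}\label{eq:separation}\min\{\prox(\xi_n,b),\prox(\xi_n,b')\}\leq\prox(b,b')\leq C(h(b)+h(b')).\end{equation}
This proves (a). For (b), the Nullstellensatz shows that $f$ decreases $\prox$ on $\overline Y(\overline K)$ by at most a constant. For (c), apply Lemma~\ref{lem:approx} with $\Lambda$ large and with $m$ shifted by a constant, discarding the values of $m$ within a bounded distance of $0$ or $n$. The resulting point $b$ lies on $\overline Y$: once $\prox(\xi_n,b)>C(h(b)+1)$, Liouville's inequality forces the defining forms of $\overline Y$ to vanish at $b$.

Put $L_0=2C_2+4$. If $I_n(b)$ has length at least $L_0$, then by (a) the integer $m=\lfloor\gamma_n(b)-L_0/2\rfloor$ is exceptional in (c) for $L=L_0$. Different $b$ give different $m$. So for each $n$ there are at most $M(L_0)$ such intervals.

Let $J$ be the largest integer such that, for every $L$, some $n$ has $J$ distinct points $b$ with $I_n(b)$ of length at least $L$. We have just seen that $J$ is finite, and $J\geq 1$ by (c). Choose $L_1\geq L_0$ so that no $n$ has $J+1$ intervals of length at least $L_1$. Suppose that $n$ has $J$ intervals of length at least $L_1$. Write them in increasing order as $[\alpha_i,\gamma_i]$, and put $\alpha_{J+1}=n$. By (c), they cover $[0,n]$ apart from a set of measure at most $W=M(L_1)+1$. Hence
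\begin{equation}\label{eq:cover}\alpha_1\leq W,\qquad\gamma_i\geq\alpha_{i+1}-W\quad(1\leq i\leq J).\end{equation}

Choose a time $n_1$ and points $b^{(1)},\ldots,b^{(J)}$, in increasing order, whose intervals have length at least $L_1+W+C_2+2$. At time $n\geq n_1$, consider the intervals of the points $f^{n-n_1}(b^{(i)})$. By (a), at time $n_1$ we have
\begin{equation}\label{eq:spacing}\alpha_{i+1}-\alpha_i\geq L_1+W+2\qquad(1\leq i\leq J).\end{equation}
At each step $\alpha_2,\ldots,\alpha_{J+1}$ increase by exactly $1$, and $\alpha_1$ by at most $1$. So \eqref{eq:spacing} persists, and the $J$ points stay distinct. If all $J$ intervals have length at least $L_1$ at time $n$, then by \eqref{eq:cover} and \eqref{eq:spacing} they have length at least $L_1+2$. By (b), they then have length at least $L_1$ at time $n+1$. Thus \eqref{eq:cover} holds for all $n\geq n_1$. For $p_n=f^{n-n_1}(b^{(1)})$, it says that
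\[h(p_n)\leq C,\qquad\prox(\xi_n,p_n)\geq cd^n.\]

Finally we show that this orbit is finite. On a small disc relatively compact in $\Omega$ and meeting the support of $\sigma$, write $G$ as the real part of a holomorphic function $\Phi$. By \eqref{eq:green} the vectors $\exp(-d^n\Phi)x_n$ are bounded there, so a subsequence converges locally uniformly. Let $n<n'$ tend to infinity in this subsequence. Each non-zero function
\[R=x_{n,i}x_{n',j}-x_{n,j}x_{n',i}\]
has size $(d^n+d^{n'},C)$, and its $\Psi$ tends to infinity on an arc of positive $\sigma$-measure. By \eqref{eq:loop}, $e_\beta\to\infty$. Since $e_\beta=\ord(R)-\ord(x_n)-\ord(x_{n'})+O(1)$, it follows that $\prox(\xi_n,\xi_{n'})\to\infty$. Hence $\prox(p_n,p_{n'})\to\infty$, and \eqref{eq:separation} gives $p_n=p_{n'}$ for some $n<n'$. So there is a periodic $p$ with $p_n=f^n(p)$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:attraction}]
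Take $p$ from Lemma~\ref{lem:periodic}. The orbit of $P$ under $f^s$ is still dense, because $Y$ is irreducible and $f$ is finite. We may therefore assume that $s=1$. Let $q=\dim Y$, let $K'=K(p)$, and let $(\Ocal,\mf)$ be the local ring of $\overline Y_{K'}$ at $p$. Put $\af_j=(f^j)^*(\mf)\Ocal$. We claim that the Hilbert--Samuel multiplicities satisfy
\begin{equation}\label{eq:multiplicity}\inf_j d^{-qj}e(\af_j)>0.\end{equation}

Suppose not. With $c$ as in \eqref{eq:attraction}, put $C_3=2[K':K]\h_f(P)/c$, and fix $j$ with $e(\af_j)(C_3d^{-j})^q<\deg\overline Y$. Let $Z_1$, say, be a coordinate which does not vanish at $p$, and let $\nu=\lceil C_3d^{-j}D\rceil$. As $D\to\infty$, the space of forms of degree $D$ on $\overline Y$ has dimension asymptotic to $\deg(\overline Y)D^q/q!$. The length of $\Ocal/\af_j^\nu$ is asymptotic to $e(\af_j)\nu^q/q!$. So for some $D$ there is a form $F$ of degree $D$, not identically zero on $\overline Y$, with $F/Z_1^D\in\af_j^\nu$.

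The points $\xi_n$ tend to $p$ in the $\beta$-adic topology. Each fixed element of $\Ocal$ is thus defined at $\xi_n$ for large $n$, and has order bounded below there. By \eqref{eq:attraction}, fixed generators of $\af_j$ have order at least $cd^{n+j}-O(1)$ at $\xi_n$. The value $y_n$ of $F/Z_1^D$ at $\xi_n$ therefore satisfies
\[\ord(y_n)\geq\nu cd^{n+j}-O(1)\geq 2[K':K]D\h_f(P)d^n-O(1).\]
But $h(y_n)\leq D\h_f(P)d^n+O(1)$. By Liouville's inequality, $y_n=0$ for all large $n$. This contradicts the density of the orbit, and proves \eqref{eq:multiplicity}.

In case (1), let $d_p$ be the local degree of $f_\infty$ at $p$. The local degree of $f^j$ at $p$ in $\PP^N$ is $(dd_p)^j$, and this bounds the length of $\Ocal/\af_j$. Lech's inequality \cite{lech} states that $e(\af)\leq q!\,e(\mf)\operatorname{length}(\Ocal/\af)$ for every $\mf$-primary ideal $\af$. With \eqref{eq:multiplicity}, it gives $dd_p\geq d^q$.

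In case (2), the completed local rings of $\overline Y$ are domains, so $f$ has a positive integral local degree at each point of $\overline Y(\overline K)$. The local degrees at the preimages of $p$ add up to $d^q$. If $d'$ is the one at $p$, then $e(\af_{j+1})=d'e(\af_j)$. By \eqref{eq:multiplicity} we have $d'=d^q$, and so $p$ has no other preimage.
\end{proof}


\section{Proof of Theorems~\ref{th:main} and~\ref{th:triangular}}

The two proofs begin in the same way. By \eqref{eq:cs}, the stated lower bound holds unless there is a small sequence. Suppose that there is one. We may replace $K$ by a finite extension, and $f$ and $P$ by iterates. So we may assume that the Zariski closure $Y$ of the orbit of $P$ is geometrically irreducible and invariant. As $\h_f(P)>0$, we have $\dim Y\geq 1$, and $\lambda_\beta>0$ for some $\beta$. We must show that $\dim Y=1$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
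Having small multiplicities at infinity is inherited by iterates. Theorem~\ref{th:attraction}(1) gives $d^{s(\dim Y-1)}<d^s$, and so $\dim Y=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Clearly (1) implies (2), and (2) implies (3) by the theorem. Suppose that (3) holds. The normalization of the periodic curve has an endomorphism of degree at least two, for which the points at infinity form a totally invariant set. It is therefore rational. Over a finite cover of $X$ we obtain a family of maps of $\PP^1$, with a marked point of positive canonical height. Such a point is preperiodic at infinitely many parameters \cite{demarco}, and these parameters are algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:triangular}]
Suppose that $\dim Y\geq 2$. The projection to the first $i$ coordinates commutes with the dynamics. For the least $i$ for which the image of $Y$ has dimension two, the closure of that image is the product of an invariant curve with $\AA^1$. After iterating and extending $K$, the normalization of this curve is either $\AA^1$ with a monic polynomial $\varphi(z)$, or $\mathbb G_m$ with $\varphi(z)=z^d$. Rescale the last coordinate $w$, and translate it by a function of $z$, to put the induced map in the form
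\begin{equation}\label{eq:skew}(z,w)\longmapsto\left(\varphi(z),\ w^d+\sum_{i=0}^{d-2}a_i(z)w^i\right).\end{equation}
In the case of $\mathbb G_m$, multiplying $w$ by a high power of $z$ makes the $a_i$ polynomials. In both cases we obtain a self-map of $\AA^2$ with a Zariski dense orbit $(z_n,w_n)$. The functions $z$ and $w$ are integral over the coordinate ring of $Y$. Hence, for all but finitely many $t$,
\begin{equation}\label{eq:inherit}\limsup_{n\to\infty}d^{-n}h(z_n(t),w_n(t))\leq C\h_{f_t}(P_t).\end{equation}

We have $\h_\varphi(z_0)>0$. Otherwise, since $z_0$ is not preperiodic, Benedetto's theorem \cite{benedetto} would make the pair $(\varphi,z_0)$ conjugate to a constant pair. The canonical height of its specializations would then be a positive constant, contrary to \eqref{eq:inherit}. So we may choose $\beta$ such that, for all large $n$, we have $\ord z_n<0$ and $\ord z_{n+1}=d\ord z_n$. Put $\kappa_n=\ord w_n/\ord z_n$, with $\kappa_n=-\infty$ if $w_n=0$. Let $\kappa_*$ be the maximum of $\deg(a_i)/(d-i)$ over the non-zero $a_i$, and let $\kappa_*=0$ if all $a_i$ vanish.

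For rational $\kappa\geq\kappa_*$, let $\Delta_\kappa$ be the polygon with vertices $(0,0)$, $(\kappa+1,0)$, $(1,1)$ and $(0,1)$. Embed $\AA^2$ by the monomials in a multiple of $\Delta_\kappa$ having integral vertices. The closure is a normal toric surface, and \eqref{eq:skew} is regular of degree $d$ in this embedding. Indeed, composition with \eqref{eq:skew} takes each embedding monomial to a polynomial with exponents in the $d$-fold dilate of the polygon. There are no common zeros at infinity, because for any non-archimedean absolute value trivial on $\overline K$, the map raises
\[\max\{1,|z|\}\max\{1,|z|^\kappa,|w|\}\]
to the $d$th power. By \eqref{eq:inherit}, Theorem~\ref{th:attraction} applies at $\beta$.

The resulting point $p$ lies on the boundary curve $E=\{z=\infty\}$. If $e$ is the denominator of $\kappa$, then $y=w^e/z^{e\kappa}$ defines a morphism to $\PP^1$ near $E$, and is a coordinate on $E$. The action on $E$ is the quotient, by $W\mapsto y=W^e$, of the polynomial
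\[\pi_\kappa(W)=W^d+\sum_{i=0}^{d-2}a_{i,\kappa}W^i,\]
where $a_{i,\kappa}$ is the coefficient of $z^{\kappa(d-i)}$ in $a_i$. If $y(p)$ is finite, then Theorem~\ref{th:attraction}(2) shows that $\pi_\kappa$ has a finite exceptional point $W_0$ with $W_0^e=y(p)$. Then $\pi_\kappa=(W-W_0)^d+W_0$. Since the coefficient of $W^{d-1}$ vanishes, $W_0=0$. So by \eqref{eq:attraction}, for every rational $\kappa\geq\kappa_*$, one of the following holds:
\begin{enumerate}
\item[(i)] $y(p)=\infty$ and $\liminf\kappa_n>\kappa$;
\item[(ii)] $y(p)=0$, $\limsup\kappa_n<\kappa$, and $\pi_\kappa=W^d$.
\end{enumerate}

Take $\kappa=\kappa_*$. In case (i), the term $w^d$ dominates in \eqref{eq:skew} at $(z_n,w_n)$ for large $n$, so $\ord w_{n+1}=d\ord w_n$. Then $\kappa_n$ is eventually equal to a rational number $\kappa'>\kappa_*$, and both alternatives fail for $\kappa'$. In case (ii), the definition of $\kappa_*$ shows that all $a_i$ vanish. Then $\kappa_*=0$ and $w_n=w_0^{d^n}\neq 0$. Replacing $w_0$ by $1/w_0$ preserves \eqref{eq:inherit} and the density of the orbit, and puts us in case (i).

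This contradiction shows that $\dim Y=1$, which proves the lower bound. The proof of Corollary~\ref{cor:main} now applies without change.
\end{proof}


\end{document}
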